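\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\V}{\mathcal V}
\newcommand{\D}{\mathcal D}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Bb}{\mathcal B}
\newcommand{\OO}{\mathcal O}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\kk}{\mathbf k}
\newcommand{\x}{\mathbf x}
\newcommand{\G}{\mathbb G_m^2}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\QAlb}{QAlb}
\DeclareMathOperator{\car}{char}
\newtheorem{bigthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Algebraic stability for endomorphisms of affine surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
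\maketitle

\section{Introduction}

In \cite{Abb}, Abboud proved that, in characteristic zero, the first dynamical degree of a dominant endomorphism of a normal affine surface is a Perron number of degree $\leq 2$. This number is the growth rate of the degrees of the iterates. We study the whole sequence of degrees. We show that it satisfies a linear recurrence, for every completion and every polarisation, unless the endomorphism is a quotient of a monomial map with an irrational angle. The method is to follow the orbit of every divisorial valuation at infinity, including those which the eigenvaluation does not attract, and to build an algebraically stable completion from these orbits.

\subsection{Degrees and algebraic stability}
Let $\kk$ be an algebraically closed field, $X_0$ a normal affine surface over $\kk$ and $f$ a dominant endomorphism of $X_0$. A \emph{completion} of $X_0$ is a normal projective surface $X$ containing $X_0$ as a dense open subset. For an ample divisor $L$ on $X$, set
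\[
\deg_L(f^n)=f^{n*}L\cdot L,\qquad \lambda_1=\lim_n\deg_L(f^n)^{1/n},
\]
and let $\lambda_2$ be the degree of the field extension defined by $f$.

We say that $f$ is \emph{algebraically stable} on $X$ if no iterate of $f$ contracts a curve of $X$ to an indeterminacy point of $f$. Then $(f^n)_X^*=(f_X^*)^n$ on numerical classes of Weil divisors, so that $\deg_L(f^n)$ satisfies a linear recurrence (see \S\ref{sec:stable}). Recurrences are only required to hold for large $n$.

\subsection{Stability on projective surfaces}
Diller and Favre \cite{DF} showed that a birational map of a surface becomes algebraically stable after finitely many blow-ups. This fails for non-invertible maps. Favre \cite{Fav} found that a monomial map has no stable model when its matrix has eigenvalues
\begin{equation}\label{eq:angle}
\lambda e^{\pm i\alpha},\qquad \alpha\notin\pi\Q .
\end{equation}
The degrees of such a map satisfy no linear recurrence \cite{HP,BK}. For other maps $\lambda_1$ is even transcendental \cite{BDJ}.

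Positive results are known for a few classes. For polynomial maps of $\C^2$, Favre and Jonsson \cite{FJ07,FJ11} constructed a completion on which an iterate is stable, and proved that the usual degrees satisfy a linear recurrence. Their argument controls a subtree of valuations whose dual classes are nef, so it does not apply above an arbitrary completion. Birkett \cite{Bir} stabilised the skew products whose base map has no superattracting cycle, and gave a skew product with no stable model. Diller and Lin \cite{DL} related stability to a rotation number for maps preserving a two-form. Gignac and Ruggiero \cite{GR} treated germs at normal surface singularities, where the obstruction is also an irrational rotation. For general affine varieties, the results on degree growth in \cite{Abb} and \cite{AX} concern $\lambda_1$ and the leading term of the degrees.

\subsection{Stable completions of affine surfaces}
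We call $f$ \emph{exceptional} if $X_0$ is the quotient of the variety $\G$ by a finite group and $f$ is induced by an endomorphism of $\G$ whose matrix satisfies \eqref{eq:angle}. These maps appear in the introduction of \cite{Abb} as the expected source of exceptions when $\lambda_1^2=\lambda_2$. Our first result is that they are the only obstruction to stability.

As in \cite{Abb}, we say that $f$ is \emph{tamely ramified} if it is separable and, at every divisorial valuation, its ramification index is invertible in $\kk$ and its residue extension is separable. This is automatic if $\car\kk=0$ or $\car\kk>\lambda_2$.

\begin{bigthm}\label{thm:A}
Suppose that $\car\kk=0$, or more generally that $f$ is tamely ramified. If $f$ is not exceptional, then
\begin{enumerate}
\item every completion of $X_0$ is dominated by a completion with rational singularities at infinity on which $f$ is algebraically stable;
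\item for every ample divisor $L$ on every completion, the sequence $\deg_L(f^n)$ satisfies a linear recurrence with integer coefficients.
\end{enumerate}
If $f$ is exceptional, then it is algebraically stable on no completion, and none of the sequences $\deg_L(f^n)$ satisfies a linear recurrence.
\end{bigthm}

There is no assumption on $\lambda_1$ and $\lambda_2$, on the units of $X_0$ or on its Picard variety. The map need not be proper, and we do not pass to an iterate. We will also see that $\G$ is the only smooth surface on which exceptions occur.

\subsection{Growth along a valuation and Perron numbers}
A \emph{Perron number} is a real algebraic integer $\geq1$ which is at least as large as the moduli of its conjugates. The bound $2$ in Abboud's theorem persists along every divisor at infinity, including those where the growth is slower than $\lambda_1^n$.

\begin{bigthm}\label{thm:B}
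Let $f$ be tamely ramified and not exceptional. Let $E$ be a prime divisor at infinity and $D$ a Cartier divisor supported at infinity, on some completion. Set $d_n=\ord_E(f^{n*}D)$. There are integers $m\geq 1$, $a$ and $b$ such that
\[
d_{n+2m}=a\,d_{n+m}+b\,d_n\qquad\text{for all large }n.
\]
If all the coefficients of $D$ at infinity are positive, then either $d_n=0$ for large $n$, or $d_n^{1/n}$ converges to the $m$-th root of a Perron number of degree $\leq2$.
\end{bigthm}

The integer $m$ is needed, already on the affine plane (see \S\ref{sec:examples}).

\subsection{Discussion on the assumptions}
Whether \emph{some} stable completion exists can be decided with no assumption on ramification. We say that $f$ is an \emph{irrational rotation} if the space of valuations at infinity contains exactly one circle and $f$ acts on this circle as a homeomorphism without periodic points.

\begin{bigthm}\label{thm:C}
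In any characteristic, the following are equivalent for a dominant endomorphism $f$.
\begin{enumerate}
\item $f$ is algebraically stable on some completion.
\item $\deg_L(f^n)$ satisfies a linear recurrence for some ample divisor $L$ on some normal projective surface birational to $X_0$.
\item $f$ is not an irrational rotation.
\end{enumerate}
A separable endomorphism is an irrational rotation if and only if it is exceptional.
\end{bigthm}

Three questions are not settled here. We do not know whether Theorems \ref{thm:A} and \ref{thm:B} hold for wildly ramified maps. We do not describe the inseparable irrational rotations. Finally, we do not show that the completion in Theorem \ref{thm:A} can be made smooth at infinity by passing to an iterate.

\subsection*{Plan of the paper}
The first part describes the graph of valuations at infinity (\S\ref{sec:graph}) and its totally invariant subgraphs (\S\ref{sec:invariant}). The second part contains the proofs of the theorems. The main step, in \S\ref{sec:orbits}, is to show that no divisorial valuation wanders. It combines an order on the graph with the integrality of log discrepancies. The use of discreteness to exclude wandering is due to Benedetto \cite{Ben} in one variable. In \S\ref{sec:stable} we pass from orbits to completions by enlarging vertex sets, as DeMarco and Faber do in \cite{DMF}. Irrational rotations are studied in \S\ref{sec:rotation}, and \S\ref{sec:examples} gives examples.

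\part{Valuations and geometry at infinity}

\section{The graph of valuations at infinity}\label{sec:graph}
We fix the notation and state the results of \cite{Abb} that we use.

\subsection{Divisors and domains}
A completion $X$ is \emph{good} if it is smooth along $\partial X=X\setminus X_0$ and $\partial X$ is a simple normal crossing divisor with at least two components, any two of which meet at most once. Let $\Cc$ be the direct limit, over good completions, of the spaces of real divisors supported at infinity. We have $f^*D\cdot f^*D'=\lambda_2\,D\cdot D'$ on $\Cc$. By \cite{Goo}, every good completion carries an ample effective divisor whose support is the boundary. We fix one such divisor $H\in\Cc$.

A valuation $v$ defines a linear form $D\mapsto v(D)$ on $\Cc$, and $v(f^*D)=(f_*v)(D)$. It is centered at infinity if and only if $v(H)>0$. The negativity lemma gives $f^{n*}H\leq C\deg_H(f^n)H$ for a constant $C$, hence
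\begin{equation}\label{eq:rate}
\limsup_n v(f^{n*}H)^{1/n}\leq\lambda_1 .
\end{equation}

Let $\V$ be the set of quasimonomial valuations centered at infinity, modulo scaling. It is the union of the dual graphs $\Gamma_X$ of the boundaries of the good completions. The edge given by a node consists of the monomial valuations $v_{s,t}$ at that node. Points of $\V$ are divisorial or irrational. We identify a divisorial point with a prime divisor $E$, and the directions at this point with the closed points of $E$. A \emph{finite graph} is a union of vertices and closed edges of some $\Gamma_X$.

A \emph{domain} is a connected component of the complement of a finite, possibly empty, set of divisorial points. Domains form a basis of the weak topology of $\V$. A \emph{branch} at $v$ is a component of $\V\setminus\{v\}$.

For any completion $X$, let $S_X\subset\V$ be the set of components of $\partial X$. The components of $\V\setminus S_X$ are the sets $U_X(p)$ of valuations centered at the closed points $p\in\partial X$. If $X$ is good, every component of $\V\setminus\Gamma_X$ is a tree attached at one divisorial point, and we write $r_X:\V\to\Gamma_X$ for the retraction.

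A divisor $D\in\Cc$ is \emph{supported} in a domain $U$ if $v(D)=0$ for $v\notin U$. Divisors supported in disjoint domains are orthogonal. We call $U$ \emph{negative} if $D^2<0$ for every $D\neq0$ supported in $U$. For instance, each $U_X(p)$ is negative. If $U$ is not negative, a Perron--Frobenius eigenvector of the intersection matrix of its curves, on a suitable good completion, is a divisor $D$ supported in $U$ with
\begin{equation}\label{eq:PF}
D\geq0,\qquad D\neq 0,\qquad D\cdot E\geq0\ \text{ for every boundary curve }E.
\end{equation}
We can take $D^2>0$ if $U$ supports some divisor of positive square.

\subsection{The induced map}
Let $\D=\{v\in\V:v(f^*H)>0\}$. It equals $\V$ exactly when $f$ is proper. We still write $f:\D\to\V$ for the map induced by $f_*$. The next lemma holds, with the same proof, for any dominant morphism between normal affine surfaces.

\begin{lemma}\label{lem:map}
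\begin{enumerate}
\item The set $\D$ is a domain. The map $f:\D\to\V$ is continuous, open and surjective, with finite fibres, and $f(v)$ is divisorial if and only if $v$ is. If $W\subset\D$ is a domain, then so is $f(W)$, and $\partial f(W)\subset f(\partial W\cap\D)$.
\item Let $X,Y$ be good completions such that $f:Y\to X$ is regular. Then $f^{-1}(\Gamma_X)$ is a union of closed edges of $\Gamma_Y$. At the node $q$ of such an edge, $f=(x^ay^b\varphi,x^cy^d\psi)$, where $\varphi,\psi$ are units and $ad\neq bc$. We have $f_*v_{s,t}=v_{as+bt,cs+dt}$, and $r_X\circ f=f\circ r_Y$ on $U_Y(q)$.
\item Every direction at a divisorial point $E\in\D$ is the direction of such an edge, for suitable $X$ and $Y$. The map on directions is the surjection $E\to f(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The assertions on fibres and types are in \cite[Chapter 4]{Abb}. A domain $U$ is the set of points centered in a connected closed subset $C$ of the boundary of some good completion $X$. Let $X'\to X$ be the normalisation of $X$ in the field extension defined by $f$. By Zariski's main theorem, the points centered in a given connected component of the preimage of $C$ in $X'$ form a domain. This domain maps onto $U$, because the group of a normal closure of the extension acts transitively on the components above $C$. Thus $f^{-1}(U)$ is a finite disjoint union of domains, each mapping onto $U$. For $U=\V$ there is only one, since the preimage of $\partial X$ supports an ample divisor.

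It follows that a component of $\V\setminus f(\partial W\cap\D)$ which meets $f(W)$ is contained in it. Every $v\in\D$ lies in arbitrarily small domains $W$ whose boundary avoids $f^{-1}(f(v))$. This proves (1).

In (2), the monomial form at a node sent to a node comes from $f^{-1}(\partial X)\subset\partial Y$. It gives the two formulas when $ad\neq bc$. At the points of $\D$ outside the edges with $ad\neq bc$, the map $r_X\circ f$ is locally constant. As $f$ is open, these points are not sent to $\Gamma_X$.

For (3), let $q\in E$. Choose $X$ such that $f(E)\in S_X$ and the image of $q$ is a node, and choose $Y$ with $E\in S_Y$. Then $q$ is a node of $\partial Y$, and the matrix of $f$ at $q$ is triangular with non-zero diagonal.
\end{proof}

We often use the following consequence of surjectivity. If a finite set $B$ is \emph{backward invariant}, that is $f^{-1}(B)\subset B$, then $f^{-1}(B)=B$ and $f$ permutes $B$. This applies to the set of non-rational curves at infinity.

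We say that $D\in\Cc$ is \emph{harmonic} on a domain $U$ if it is orthogonal to all divisors supported in $U$.

\begin{lemma}\label{lem:harm}
If $U$ is negative, the values on $U$ of a divisor harmonic on $U$ are determined by its values on $\partial U$. If $W\subset\D$ is a domain, $f(W)\subset U$ and $D$ is harmonic on $U$, then $f^*D$ is harmonic on $W$.
\end{lemma}

\begin{proof}
If a harmonic divisor vanishes on $\partial U$, its part in $U$ has square zero. The second assertion is the projection formula.
\end{proof}

\subsection{Dual divisors and the eigenvaluation}
We write $\QAlb(X_0)=0$ if $X_0$ has only constant units and a resolution of a completion has trivial Albanese variety. Suppose that this holds. We recall some facts from \cite[Chapters 3, 11 and 12]{Abb}, which rest on \cite{BFJ}.

The space $\Cc$ embeds in the Picard--Manin space, where the Hodge index theorem holds and $f^*$ has spectral radius $\lambda_1$. Each quasimonomial valuation $v$ has a dual class $Z_v$ in the closure of $\Cc$, defined by $Z_v\cdot D=v(D)$. The class $Z_E$ dual to $\ord_E$ lies in $\Cc$ and has rational coefficients. On the edge joining $E$ and $F$,
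\begin{equation}\label{eq:edge}
Z_{v_{s,t}}\cdot Z_{v_{s',t'}}=(sZ_E+tZ_F)\cdot(s'Z_E+t'Z_F)-\min(st',s't).
\end{equation}
So $Z_v$ depends continuously on $v$ along an edge. If $H$ is defined on $X$ and valuations are normalised by $v(H)=1$, then
\begin{equation}\label{eq:deeper}
Z_v^2<Z_{r_X(v)}^2\qquad\text{for }v\notin\Gamma_X .
\end{equation}
This also holds for infinitely singular $v$.

Set $\Nn=\{v\in\V:Z_v^2\geq0\}$. A non-zero rational polynomial of degree $\leq2$ has no irrational double root. So, by \eqref{eq:edge}, an irrational point of $\Nn$ is a limit of divisorial points of $\Nn$ on the same edge.

\begin{thm}[\cite{Abb}]\label{thm:abboud}
Suppose that $\QAlb(X_0)=0$ and $\lambda_1^2>\lambda_2$. There are a nef and effective class $\theta^*$ in the closure of $\Cc$ and a quasimonomial or infinitely singular valuation $v_*$ such that
\[
f^*\theta^*=\lambda_1\theta^*,\qquad f_*v_*=\lambda_1v_*,\qquad Z_{v_*}^2\geq0,\qquad Z_{v_*}\cdot\theta^*=1,
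\]
and $\lambda_1^{-n}v(f^{n*}D)\to(Z_v\cdot\theta^*)\,v_*(D)$ for all divisorial $v$ and all $D\in\Cc$. If $v_*$ is infinitely singular, every completion is dominated by a good completion $X$ on which the center $p$ of $v_*$ lies on a single boundary curve, $f$ is regular at $p$ and $f(p)=p$.
\end{thm}

In this situation, $\Bb$ denotes the set of divisorial points $v$ with $Z_v\cdot\theta^*>0$.

\section{Invariant graphs}\label{sec:invariant}
We construct a totally invariant finite graph on which the dynamics is simple. There is no assumption on the characteristic in this section.

\subsection{The core}
Let $\Gamma$ be the union of the circles of $\V$ and of the arcs joining them. It is the largest finite graph all of whose points have valence $\geq2$. It is empty when $\V$ is a tree.

\begin{lemma}\label{lem:core}
We have $f^{-1}(\Gamma)=\Gamma$, and $f:\Gamma\to\Gamma$ is a covering. If $\Gamma$ is not a circle, this covering is a homeomorphism.
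\end{lemma}

\begin{proof}
By Lemma \ref{lem:map}, $f^{-1}(\Gamma)$ is a finite graph whose valence at $v$ is at least the valence of $\Gamma$ at $f(v)$. So it is contained in $\Gamma$. The points of $\Gamma$ of valence $\geq3$ form a finite backward invariant set. Hence $f$ permutes them and preserves their valences. It follows that $f^{-1}(\Gamma)$ is open and closed in $\Gamma$ and that $f$ is a local homeomorphism on it. A point of valence $\geq3$ has only one preimage.
\end{proof}

\begin{lemma}\label{lem:branches}
Let $R\supset\Gamma$ be a non-empty connected finite graph with $f^{-1}(R)=R$. Then $U\mapsto f(U\cap\D)$ is a surjection of the set of components of $\V\setminus R$ onto itself. The components which are not negative form a finite backward invariant set.
\end{lemma}

\begin{proof}
As $\D$ is connected and contains $R$, the set $U\cap\D$ is a domain. The first assertion follows from Lemma \ref{lem:map}. A component which is not negative meets $S_X$ for any given $X$, so there are finitely many. Suppose that $U$ supports a divisor $D$ as in \eqref{eq:PF} and that $U'$ maps to $U$. Let $D'$ be the part of $f^*D$ in $U'$. It is effective and non-zero, and $D'\cdot F=D\cdot f_*F\geq0$ for each of its curves $F$. So $D'^2\geq0$.
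\end{proof}

\subsection{The circle at infinity}
The next proposition applies in particular to irrational rotations.

\begin{prop}\label{prop:circle}
Suppose that $\Gamma$ is a circle containing no non-empty finite backward invariant set. Then $\D=\V$ and the components of $\V\setminus\Gamma$ are negative. The cone of valuations over $\Gamma$ has polar coordinates $(\rho,\vartheta)\in\R_{>0}\times\R/\beta\Z$ with the following properties.
\begin{enumerate}
\item On each edge, $\rho e^{i\vartheta}$ is an area preserving linear function of the weights $(s,t)$.
\item $f_*(\rho,\vartheta)=(\lambda\rho,\vartheta+\alpha)$, where $\lambda=\sqrt{\lambda_2}>1$ and $\alpha/\beta\notin\Q$.
\item Let $h$ be a function on the cone which is linear on each closed edge of some good completion. Let $D_h\in\Cc$ be equal to $h$ on $\Gamma$ and harmonic outside $\Gamma$. Then $f^*D_h=D_{h\circ f_*}$ and, restricting functions to $\rho=1$,
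\[
D_{h_1}\cdot D_{h_2}=\int_0^\beta(h_1h_2-h_1'h_2')\,d\vartheta .
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The linear structure.} By Lemmas \ref{lem:map}(3) and \ref{lem:branches}, the points of $\Gamma$ where a non-negative component is attached form a finite backward invariant set. So all components are negative.

Let $E_i$ be the curves of a good completion which lie on $\Gamma$. Let $\hat E_i$ be the divisor harmonic outside $\Gamma$ obtained by adding to $E_i$ a combination of curves outside $\Gamma$. It is effective, and positive on every component attached at $E_i$. We lift these divisors to the universal cover of $\V$, so that $i\in\Z$. Finite combinations of lifted curves have an intersection form. The projection formula holds for a lift $\tilde f$ of $f$, since it is local along each curve.

Define $u_i\in\Q^2$ by taking for $u_0,u_1$ the standard basis and requiring
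\[
u_{i-1}+(\hat E_i^2)\,u_i+u_{i+1}=0 .
\]
Then $\det(u_i,u_{i+1})=1$. We send the valuation $v_{s,t}$ at $E_i\cap E_{i+1}$ to $su_i+tu_{i+1}$. This is compatible with blow-ups, and defines a local homeomorphism from the cone over the universal cover $\tilde\Gamma$ to $\R^2\setminus\{0\}$. The deck transformation acts by a matrix $\tau\in\mathrm{SL}_2(\Q)$.

Let $\ell$ be a linear form with $\ell(u_i)>0$ for $a<i<b$ and $\ell(u_a),\ell(u_b)\geq0$. The divisor $\sum_{a<i<b}\ell(u_i)\hat E_i$ is positive everywhere over the interval $(E_a,E_b)$, and has non-positive intersection with each of its curves. By Zariski's lemma, the intersection form is negative semi-definite over this interval. On the other hand, the lift of $H$ truncated to $N$ periods has square $NH^2-O(1)$. Hence the argument of $u_i$ is unbounded in both directions.

We can therefore define $\sigma:\tilde\Gamma\to\tilde\Gamma$ by increasing the argument by $\pi$. It is a homeomorphism without fixed points. It commutes with the deck transformation and preserves divisorial points. For a divisorial point $a$, the linear form vanishing at $a$ gives a divisor $D_a$ over $(a,\sigma a)$, orthogonal to each of its curves. By Zariski's lemma, its multiples are the only divisors of square zero supported over $(a,\sigma a)$. Smaller intervals are negative.

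\emph{The action of $f$.} Suppose first that $f$ has degree $d>0$ on $\Gamma$. By the projection formula $\tilde f^*D_a$ has square zero, and it is supported over $(\tilde f^{-1}a,\tilde f^{-1}\sigma a)$. Thus $\sigma\tilde f^{-1}\leq\tilde f^{-1}\sigma$, that is
\begin{equation}\label{eq:sigma}
\tilde f\circ\sigma\leq\sigma\circ\tilde f .
\end{equation}
Iterating, $\tilde f\sigma^n\leq\sigma^n\tilde f$. Dividing by $n$ we get $d\kappa\leq\kappa$, where $\kappa>0$ is the translation number of $\sigma$. So $d=1$. In general this applies to $f^2$, so $f$ is a homeomorphism of $\Gamma$. It has no periodic point, hence it preserves the orientation.

This homeomorphism is piecewise M\"obius. By Denjoy's theorem, which holds for piecewise smooth maps \cite[Chapter VI]{Her}, it is conjugate to an irrational rotation of the circle. In the conjugating coordinate, \eqref{eq:sigma} says that the continuous function $\sigma(a)-a$ does not decrease along orbits. Orbits are dense, so it is constant and \eqref{eq:sigma} is an equality. Therefore $\tilde f^*D_a$ is a positive multiple of $D_{\tilde f^{-1}a}$. Since the latter is positive everywhere over its interval, $\D=\V$. Using two nearby values of $a$, we see that $\tilde f_*$ is locally linear. So it is given by a matrix $A$ commuting with $\tau$.

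If $A$ or $\tau$ were non-scalar with a real eigenvector, its eigenlines would give a finite invariant subset of $\Gamma$. So we can identify $\R^2$ with $\C$, preserving areas, in such a way that $\tau=e^{i\beta}$ and $A=\lambda e^{i\alpha}$. Here $\beta$ and $\alpha$ are the amounts by which the deck transformation and $\tilde f$ increase the argument. We have $\alpha/\beta\notin\Q$ since there is no periodic point.

The identity $f^*D_h=D_{h\circ f_*}$ follows from Lemma \ref{lem:harm}. Across the ray of $u_i$, the linear form defining $h$ changes by $(D_h\cdot\hat E_i)\det(u_i,\cdot)$. Hence
\[
h''+h=\sum_i(D_h\cdot\hat E_i)\,|u_i|\,\delta_{\arg u_i},
\]
and integration by parts gives (3). It follows that $\lambda^2=\lambda_2$. If $\lambda=1$, then $f_*$ preserves the finite set of integer valued valuations on $\Gamma$ of any given norm, which produces a periodic point. So $\lambda>1$.
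\end{proof}

\subsection{Frames}
\begin{dfn}
A \emph{frame} is a non-empty connected finite graph $R\supset\Gamma$ such that some iterate $g$ of $f$ satisfies $g^{-1}(R)=R$ and acts on $R$ as a homeomorphism all of whose orbits converge. It is \emph{full} if no component of $\V\setminus R$ supports a divisor of positive square.
\end{dfn}

\begin{prop}\label{prop:frame}
Suppose that $f$ is not an irrational rotation. If $\Gamma\neq\emptyset$, then $\Gamma$ is a frame. If $\QAlb(X_0)\neq0$ or $\lambda_1^2=\lambda_2$, then there is a full frame.
\end{prop}

The case $\lambda_1^2=\lambda_2$ uses a fixed point argument modelled on \cite{FJ07}.

\begin{lemma}\label{lem:resonant}
Suppose that $\QAlb(X_0)=0$ and $\lambda_1^2=\lambda_2$, and that a component $U$ of $\V\setminus\Gamma$ supports a divisor of positive square. Then some divisorial point $E\in\Nn$ satisfies $f^{-2}(E)=\{E\}$.
\end{lemma}

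\begin{proof}
By the Hodge index theorem, a divisor of positive square vanishes nowhere on $\Nn$. So $\Nn$ is contained in the tree $U$. If $u$ is divisorial and $Z_u^2<0$, then $Z_u^\perp$ contains a divisor of positive square, hence some branch at $u$ supports one. Thus $u$ does not separate two points of $\Nn$, and $\Nn$ is connected.

We show that $\Nn\neq\emptyset$. Let $u,v,w$ be divisorial, with $u$ separating $v$ from $w$ and $Z_u^2\neq0$. The divisor $Z_u^2Z_v-(Z_u\cdot Z_v)Z_u$ vanishes at $u$. Its part in the branch containing $w$ is orthogonal to all boundary curves other than $u$. This part is thus a multiple of $Z_u$ which vanishes at $u$, so it is zero. We obtain
\begin{equation}\label{eq:markov}
Z_u^2\,(Z_v\cdot Z_w)=(Z_u\cdot Z_v)(Z_u\cdot Z_w).
\end{equation}
Take $D$ supported in $U$, as in \eqref{eq:PF}, with $D^2>0$ and defined on a good completion $X$. Suppose that $\Nn=\emptyset$. By \eqref{eq:edge}, after blowing up nodes, $Z_E\cdot Z_F<0$ whenever $E,F\in S_X\cap\overline U$ are equal or adjacent. By \eqref{eq:markov} this holds for all $E,F\in S_X\cap\overline U$. But $D=\sum(D\cdot E)Z_E$ is a non-negative combination of these classes, which contradicts $D^2>0$.

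Let $v\in\Nn$. Then $v\in\D$, because $(f^*H)^2>0$. The class $W=\lambda_2Z_v-f^*Z_{f_*v}$ is orthogonal to $f^*\Cc$. So $W^2<0$ unless $W=0$, and $\lambda_2^2Z_v^2=W^2+\lambda_2Z_{f_*v}^2$. Hence
\begin{equation}\label{eq:push}
Z_{f_*v}^2\geq\lambda_2Z_v^2,\quad\text{with equality only if } f^*Z_{f_*v}=\lambda_2Z_v .
\end{equation}
In particular $f(\Nn)\subset\Nn$.

Choose a good completion $X$ on which $H$ is defined, and a good completion $Y$ above it such that $f:Y\to X$ is regular. By \eqref{eq:deeper}, $r_Y\circ f$ maps the non-empty compact tree $\Nn\cap\Gamma_Y$ to itself, so it has a fixed point $v$. Suppose that $f(v)\neq v$. Then $f(v)$ lies in a branch $B$ at $v$ disjoint from $\Gamma_Y$, and $f^*H=cH$ on $\overline B$ for a constant $c>0$. By Lemma \ref{lem:map}, $f(B)$ is a branch at $f(v)$ disjoint from $\Gamma_X$. So $f(B)\subset B$, and \eqref{eq:rate} gives $c^2\leq\lambda_2$. Normalising by $H$, we get $Z_{f(v)}^2\geq Z_v^2$ from \eqref{eq:push}. This contradicts \eqref{eq:deeper}.

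Thus $f_*v=cv$, with $c\leq\lambda_1$. Equality holds in \eqref{eq:push}, so $f^*Z_v=(\lambda_2/c)Z_v$. The spectral radius of $f^*$ is $\lambda_1$, hence $c=\lambda_1$. If $v$ is irrational, then $f_*^2$ acts on the weights near $v$ by a rational matrix. This matrix has an irrational eigenline for the rational eigenvalue $\lambda_2$, so it is scalar. In all cases $f^2$ fixes a divisorial point $E\in\Nn$.

The same reasoning gives $f^{2*}Z_E=\lambda_2Z_E$. Every $E'\in f^{-2}(E)$ satisfies $f^{2*}Z_E\cdot E'>0$ by the projection formula, so $E'=E$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:frame}]
Suppose that $\Gamma\neq\emptyset$. By Lemma \ref{lem:core} and Proposition \ref{prop:circle}, $f$ is a homeomorphism of $\Gamma$ with a periodic point. We can cut $\Gamma$ into arcs on which an iterate acts as an increasing homeomorphism. So $\Gamma$ is a frame.

Let $E$ be a divisorial point which is totally invariant under an iterate. If $\Gamma=\emptyset$, then $\{E\}$ is a frame. If $R$ is a frame, so is the union $R'$ of $R$ and the arc from $E$ to $R$. Indeed, for a suitable iterate $g$, every point of $g^{-1}(R')$ outside $R\cup\{E\}$ has valence $\geq2$ in this graph. Hence $g^{-1}(R')=R'$, and $g$ is locally injective on the arc. So any finite set of such points $E$ lies in a frame.

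Suppose that the Albanese variety is not trivial. The pull-back of an ample class by the Albanese map is a non-zero nef class orthogonal to all rational curves. It is not orthogonal to $H$, so there are non-rational curves at infinity. A frame containing all of them is full by the Hodge index theorem.

Suppose that there is a non-constant unit $\varphi$. On a suitable good completion it defines a fibration whose fibres over $0$ and $\infty$ lie in the boundary. Every horizontal curve meets every connected component of these fibres. If there are at least two horizontal boundary curves, they therefore lie in $\Gamma$. Otherwise there is exactly one, say $E$. The divisor of $f^*\varphi$ is supported at infinity and has degree zero on fibres, so it is vertical. Thus $f^*\varphi$ is constant on vertical curves, and $f^{-1}(E)=\{E\}$. In both cases some frame contains all horizontal boundary curves, and it is full.

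Suppose finally that $\QAlb(X_0)=0$ and $\lambda_1^2=\lambda_2$. If $\Gamma$ is not a full frame, Lemma \ref{lem:resonant} provides a point $E\in\Nn$. A frame containing $E$ is full, because divisors supported outside it are orthogonal to $Z_E$.
\end{proof}

\part{Dynamics at infinity and stability}

\section{Orbits of divisorial valuations}\label{sec:orbits}
In this section and the next one, $f$ is not an irrational rotation. We show that, for tamely ramified maps, every infinite orbit can be enclosed in small domains with finitely many boundary points in total.

\subsection{Captured points}
We say that an orbit is \emph{finite} if it is preperiodic or leaves $\D$.

\begin{dfn}
Let $v$ be divisorial. A \emph{trap} for $v$ is a sequence of domains $U_n\subset\D$, defined for large $n$, such that
\[
f^n(v)\in U_n,\qquad f(U_n)\subset U_{n+1},\qquad \#\partial U_n\leq2,\qquad \textstyle\bigcup_n\partial U_n\text{ is finite.}
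\]
The point $v$ is \emph{captured} if its orbit is finite or if, for every finite set $S$ of divisorial points, it has a trap disjoint from $S$. Otherwise it is \emph{loose}.
\end{dfn}

The image of a loose point is loose. A point captured for $f^m$ is captured for $f$: take a trap for $f^m$ disjoint from $\bigcup_{j<m}f^{-j}(S)$, and insert its images under $f,\dots,f^{m-1}$. So we may pass to iterates when proving that points are captured.

\begin{lemma}\label{lem:converge}
A divisorial point whose orbit converges to a point of $\D$ is captured. The divisorial points of a frame are captured. In the situation of Theorem \ref{thm:abboud}, so are the points of $\Bb$.
\end{lemma}

\begin{proof}
Let $v_n=f^n(v)$ be an infinite orbit converging to $w\in\D$, so that $f(w)=w$. Take a good completion $X$ with $S\subset S_X$ and $w\in\Gamma_X$, and a good completion $Y$ above it such that $f:Y\to X$ is regular.

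Suppose that $w$ is irrational. Near $w$, the map $f$ commutes with $r_X$ and acts on the edge by a M\"obius map with rational coefficients. The rational points $r_X(v_n)$ eventually form an orbit of this map, converging to $w$. Such a map has no irrational parabolic fixed point, so $w$ is attracting. Choose a small open interval $I\ni w$ with rational endpoints and $f(I)\subset I$. The constant sequence $r_X^{-1}(I)$ is a trap.

Suppose that $w$ is a divisor $E$, which we may assume to be in $S_X$. For large $n$, the center of $v_n$ on $Y$ is a closed point $p_n\in E$, and $p_{n+1}=f_{|E}(p_n)$. If the $p_n$ are distinct, then $U_Y(p_n)=U_X(p_n)$ for large $n$, and these domains form a trap. Otherwise we pass to an iterate for which $p_n$ is a constant $p$. By Lemma \ref{lem:map}(3) we may assume that $p$ is a node where $f$ has the monomial form. Then $f$ acts on the corresponding edge by a M\"obius map fixing $E$, and $r_X(v_n)\to E$. So $f(I)\subset I$ for all small intervals $I=(E,w')$, and $r_X^{-1}(I)$ is a trap when $w'$ is divisorial.

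This covers frames. It also covers $\Bb$ when $v_*$ is quasimonomial, since the orbits of points of $\Bb$ converge to $v_*$. If $v_*$ is infinitely singular, the domain $U_X(p)$ of Theorem \ref{thm:abboud} is a trap.
\end{proof}

\subsection{Monotonicity}
After passing to an iterate, we can choose a connected set $R\supset\Gamma$ and a divisorial point $o\in R$ such that
\begin{equation}\label{eq:root}
f^{-1}(o)\subset R\quad\text{and every divisorial point of $R$ is captured.}
\end{equation}
Any frame will do. If there is no frame, then by Proposition \ref{prop:frame} the graph $\V$ is a tree and Theorem \ref{thm:abboud} applies. On each good completion, the divisor defined by $\theta^*$ is nef and effective. Its support is connected, by the Hodge index theorem and the non-degeneracy of the intersection form on $\Cc$. So every divisorial point between two points of $\Bb$ is in $\Bb$. Since $f^{-1}(\Bb)\subset\Bb$, we can take for $R$ the subtree spanned by $\Bb$.

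Write $v\leq w$ if every path from $o$ to $w$ passes through $v$. The points below a given point are totally ordered.

\begin{lemma}\label{lem:monotone}
Let $v$ be loose.
\begin{enumerate}
\item If $v<w$ and $w\in\D$, then $f(v)<f(w)$.
\item For $m\geq1$, the points $v$ and $f^m(v)$ are not comparable.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $v\notin R$, so the branch $U$ at $v$ containing $w$ is a tree disjoint from $R$. The domain $f(U\cap\D)$ does not contain $o$, and its boundary is contained in $\{f(v)\}$. So it is a branch at $f(v)$, and (1) follows.

Suppose that $v$ and $g(v)$ are comparable, where $g=f^m$. By (1), the sequence $v_k=g^k(v)$ is strictly monotone. If it lies in a compact segment, then it converges. Its limit is in the domain of definition of $g$, because preimages of finite graphs are compact. This contradicts Lemma \ref{lem:converge}.

Otherwise the sequence is increasing and has no upper bound. Let $U_k$ be the branch at $v_k$ containing $v_{k+1}$. These branches decrease and have empty intersection. For large $k$, the branch $U_k$ avoids a given finite set $S$ and the boundary of the domain of $g$. Then $g$ is defined on $U_k$, and $g(U_k)\subset U_k$ by (1). This is a trap, which is again a contradiction.
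\end{proof}

\subsection{Tamely ramified endomorphisms}
\begin{thm}\label{thm:captured}
If $f$ is tamely ramified, every divisorial point is captured.
\end{thm}

\begin{proof}
Iterates of $f$ are tamely ramified, so we may assume \eqref{eq:root}. Suppose that $E$ is loose, and let $S$ be a finite set which meets all of its traps.

\emph{Log discrepancies.} Fix a rational two-form $\omega\neq0$. For a divisorial valuation, set $A_\omega(t\ord_F)=t(1+\ord_F\omega)$. Tame ramification gives
\[
A_\omega(f_*u)=A_{f^*\omega}(u).
\]
Choose a good completion $X$ on which $H$ and $f^*H$ are defined and such that $S_X$ contains $S$, $o$ and $f^{-1}(o)$. We also require that the union $\Delta$ of $\partial X$ and the zeros and poles of $\omega$ and $f^*\omega$ has simple normal crossings along $\partial X$. Let $T\subset\V$ be the set of valuations which are monomial with respect to $\Delta$. It is the union of $\Gamma_X$ and finitely many half-open rays.

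Let $a(u)$ be the log discrepancy of the pair $(X,\Delta)$ at a divisorial valuation $u$. It is homogeneous and vanishes on $T$, and $a(\ord_F)$ is a positive integer for $F\notin T$. A component $U$ of $\V\setminus T$ is a branch at a divisorial point $w\in T$. Normalise the valuations of $\overline U$ so that they take the same value on $H$. Then every divisor supported on $\Delta$ is constant on $\overline U$, so
\[
a(u)=A_\omega(u)-A_\omega(w)=A_{f^*\omega}(u)-A_{f^*\omega}(w)\qquad(u\in\overline U).
\]
Up to an affine change, $a$ is the thinness of the relative valuative tree $\overline U$ (see \cite[Chapters 3 and 6]{FJ04}). It increases strictly along segments starting at $w$, as one checks by induction on blow-ups.

Since $f^*H$ is constant on $\overline U$, we have $\overline U\subset\D$ as soon as $U$ meets $\D$. The images of the valuations of $\overline U$ then take the same value on $H$. Therefore, if $u,u'\in\overline U$ are divisorial and their images lie in the closure of a single component of $\V\setminus T$, then
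\begin{equation}\label{eq:length}
a(f_*u)-a(f_*u')=a(u)-a(u').
\end{equation}

\emph{Minimal times.} Set $v_n=f^n_*\ord_E$. The set $T\setminus\Gamma$ is covered by finitely many edges and rays, each of which is totally ordered. By Lemma \ref{lem:monotone}, $v_n\notin T$ for large $n$. We only consider such $n$. Let $U_n$ be the component of $\V\setminus T$ containing $v_n$, and let $w_n$ be its boundary point, with $w_n(H)=v_n(H)$. The numbers $a_n=a(v_n)$ are positive integers. So there are infinitely many $n$ such that $a_n\leq a_k$ for all $k\geq n$. We call them \emph{minimal}.

Let $n$ be minimal, and set $W_j=f^j(U_n)$ and $u_j=f^j_*w_n$. We claim that, for all $j\geq0$,
\begin{equation}\label{eq:claim}
W_j\text{ is a branch at }u_j,\qquad W_j\subset U_{n+j},\qquad a_{n+j}-a(u_j)=a_n .
\end{equation}
This is clear for $j=0$. Assume it for $j$, and put $k=n+j+1$. Since $W_j$ avoids $f^{-1}(o)$, the domain $W_{j+1}$ is a branch at $u_{j+1}$ which contains $v_k$ and not $o$. Suppose that $u_{j+1}\notin\overline{U_k}$. Then some divisorial point $u$ strictly between $u_j$ and $v_{k-1}$ is mapped to $w_k$. By \eqref{eq:length},
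\[
a_k=a_{k-1}-a(u)<a_{k-1}-a(u_j)=a_n,
\]
which contradicts minimality. So $u_{j+1}\in\overline{U_k}$. It follows that $W_{j+1}\subset U_k$, and \eqref{eq:length} gives the last equality in \eqref{eq:claim}.

\emph{Conclusion.} If $n$ is minimal, then $w_n$ is loose. Indeed, the domains $W_j$ avoid $S$. If the orbit of $w_n$ were finite, they would form a trap for $v_n$. If $w_n$ had a trap $(U'_j)$ disjoint from $S$, then $(U'_j\cup W_j)$ would be a trap for $v_n$, because $\partial W_j\subset U'_j$. Both are excluded by the choice of $S$.

Choose minimal times $n<k$ such that $w_n$ and $w_k$ lie on the same edge or ray of $T$. They are comparable, since they are not in $\Gamma$. Set $g=f^{k-n}$. By \eqref{eq:claim} we have $g(w_n)\in\overline{U_k}$, so $w_k\leq g(w_n)$. If $w_n\leq w_k$, then $w_n\leq g(w_n)$. If $w_k<w_n$, then $g(w_k)<g(w_n)$, so $w_k$ and $g(w_k)$ lie below the same point and are comparable. Both cases contradict Lemma \ref{lem:monotone}.
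\end{proof}

\section{Stable completions}\label{sec:stable}
We now prove the positive statements of the introduction. Recall that $f$ is not an irrational rotation.

\subsection{From traps to completions}
\begin{lemma}\label{lem:stable}
Let $S$ be a finite set of captured points. There is a finite set $S'\supset S$ of divisorial points such that $f$ is algebraically stable on any completion $X$ with $S_X=S'$.
\end{lemma}

\begin{proof}
For each point of $S$ with infinite orbit choose a trap disjoint from $S$, and let $\Omega\subset\D$ be the union of all their domains. It is open, $f(\Omega)\subset\Omega$, and $\partial\Omega$ is a finite set of divisorial points. Let $S'$ consist of the points outside $\Omega$ in the forward orbits of $S\cup\partial\Omega$. It contains $S\cup\partial\Omega$. It is finite, because $f(\partial\Omega\cap\D)\subset\overline\Omega$.

Suppose that an iterate of $f$ contracts a curve $C\subset X$ to a point $p$. If $p\in X_0$, then $f$ is regular at $p$. Otherwise $C\in S'$, and its image in $\V$ lies in $\Omega\cap U_X(p)$. The connected set $U_X(p)$ avoids $\partial\Omega$, so it is contained in $\Omega$. Its image is then at infinity and avoids $S'$. Hence no divisor above $p$ is mapped onto a curve of $X$, and $f$ is regular at $p$ by Zariski's main theorem.
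\end{proof}

On a normal surface we use Mumford's pull-back and intersection product. For a Weil divisor $D$ on $X$, let $f_X^*D$ be the divisor on $X$ defined by the total transform $f^*D$.

\begin{lemma}\label{lem:recurrence}
If $f$ is algebraically stable on $X$, then $(f^n)^*_X=(f_X^*)^n$. For every Cartier divisor $L$ on $X$, the sequence $f^{n*}L\cdot L$ satisfies a linear recurrence with integer coefficients.
\end{lemma}

\begin{proof}
The difference between $f^*D$ and the pull-back of $f_X^*D$ is supported above the indeterminacy points of $f$. By stability, $f^n_*\ord_C$ vanishes on it for every curve $C\subset X$. So $(f^{n+1})_X^*=(f^n)_X^*f_X^*$. Numerical classes form a finite dimensional $\Q$-vector space, which gives a recurrence. By Fatou's lemma, the minimal recurrence of an integer sequence has integer coefficients.
\end{proof}

\begin{prop}\label{prop:tame}
If $f$ is tamely ramified, then assertions (1) and (2) of Theorem \ref{thm:A} and the conclusion of Theorem \ref{thm:B} hold.
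\end{prop}

\begin{proof}
Let $X$ be a good completion above the given one. By Theorem \ref{thm:captured}, Lemma \ref{lem:stable} applies to $S=S_X$. The points of $S'\setminus S_X$ are centered at smooth points of $X$. Blow up the product of the corresponding simple complete ideals. The result is a completion whose set of boundary curves is $S'$. Its singularities at infinity are sandwiched, hence rational \cite{Spi}. This proves (1), and (2) follows from Lemma \ref{lem:recurrence}.

We turn to Theorem \ref{thm:B}. If the orbit of $E$ is finite, then $d_{n+m}=e\,d_n$ for large $n$, for some integers $m,e$. Otherwise, take a good completion $X$ on which $D$ is defined, and a trap $(U_n)$ for $E$ disjoint from $S_X$. Each $U_n$ is negative and $D$ is harmonic on it. By Lemma \ref{lem:harm}, all the $f^{j*}D$ are harmonic on $U_n$. The restrictions of harmonic divisors to $U_n$ form a space of dimension $\leq2$, defined over $\Q$.

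Let $B=\bigcup\partial U_n$. Only finitely many domains with boundary in $B$ meet the finite set $f(B\cap\D)$. If infinitely many $U_n$ meet this set, then $U_n=U_{n+m}$ for some $n$ and $m\geq1$. The operator $f^{m*}$ acts on the space above, and its characteristic polynomial gives the recurrence. Otherwise, for large $n$, the points of $\partial U_n$ have finite orbits. By Lemma \ref{lem:harm} there are constants $c_F$ such that
\[
d_{n+j}=\sum_{F\in\partial U_n}c_F\ord_F(f^{j*}D)\qquad(j\geq0),
\]
and the recurrence follows from the case of finite orbits. Its coefficients can be taken in $\Z$ by Fatou's lemma.

Suppose that $D$ has positive coefficients and that $d_n$ is not eventually zero. Then $0<d_{n+1}\leq Cd_n$ for a constant $C$. By Pringsheim's theorem, the minimal recurrence of $(d_{mk})_k$ has a positive root $\mu$ of maximal modulus, which is a Perron number of degree $\leq2$. After doubling $m$, we may assume that $-\mu$ is not a root. Then $d_n^{1/n}\to\mu^{1/m}$.
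\end{proof}

\subsection{Positive characteristic}
\begin{prop}\label{prop:wild}
In any characteristic, $f$ is algebraically stable on some completion.
\end{prop}

\begin{proof}
By Proposition \ref{prop:tame} we may assume that $\car\kk>0$. We first find a finite set $S$ of captured points such that all components of $\V\setminus S$ are negative.

Suppose that there is a full frame $R$, and start with its vertices. By Lemma \ref{lem:branches}, the non-negative components $U$ of $\V\setminus R$ are finite in number and are fixed by an iterate $g$. In each of them, take a divisorial point $w$ on an edge leaving $R$, so close to $R$ that $g(w)$ lies on the same edge. By Lemma \ref{lem:monotone}, $w$ is captured. The intersection form is negative semi-definite on $U$, so the components of $U\setminus\{w\}$ are negative by Zariski's lemma. We add these points $w$ to obtain $S$.

If there is no full frame, Theorem \ref{thm:abboud} applies. By the Hodge index theorem, it is enough to find $S\subset\Bb$ such that the classes $Z_E$, $E\in S$, span a space containing a class of positive square. If $v_*$ is infinitely singular, then $E=r_X(v_*)$ has $Z_E^2>0$ by \eqref{eq:deeper}, and this forces $E\in\Bb$. Otherwise there is $E\in\Nn\cap\Bb$, equal or close to $v_*$. As $Z_E\cdot E=1$, there is an edge at $E$ whose divisorial points $F$ near $E$ satisfy $Z_E\cdot Z_F\neq0$. They lie in $\Bb$ by continuity. One of the classes $Z_E\pm\varepsilon Z_F$ has positive square for small $\varepsilon$.

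Add to $S$ the vertices of $\Gamma$ and the non-rational curves, all of which are captured. Let $S'$ be given by Lemma \ref{lem:stable}, and let $Y$ be a good completion with $S'\subset S_Y$. The curves of $S_Y\setminus S'$ form a negative definite disjoint union $N$ of trees of smooth rational curves. Adding an effective $\Q$-divisor supported on $N$ to an ample divisor, we get a nef and big divisor $L$ of degree zero exactly on the curves of $N$. A multiple of $L$ is trivial on $N$.

By Keel's theorem \cite{Kee}, in positive characteristic a nef divisor is semiample if its restriction to its reduced exceptional locus is semiample. So $L$ contracts $N$, and we obtain a completion $X$ with $S_X=S'$.
\end{proof}

\section{Irrational rotations}\label{sec:rotation}
We show that irrational rotations have no stable model, and we identify the separable ones. We use the notation of Proposition \ref{prop:circle}.

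\subsection{The degrees}
\begin{prop}\label{prop:norec}
Let $f$ be an irrational rotation and let $L$ be an ample divisor on a normal projective surface birational to $X_0$. Then $\deg_L(f^n)$ satisfies no linear recurrence.
\end{prop}

\begin{proof}
We work with numerical classes on all birational models. Let $\mathcal H$ be the space of classes of the divisors $D_h$. It contains a class of positive square, because $\sum\ord_{E_i}(H)\hat E_i$ has square $\geq H^2$. So the intersection form is negative definite on $\mathcal H^\perp$. Since $f^*\mathcal H=\mathcal H$, the operator $\Phi=\lambda^{-1}f^*$ maps $\mathcal H^\perp$ isometrically into itself. Let $\langle\cdot,\cdot\rangle$ be minus the intersection form on this space.

Pull $L$ back to a resolution of a good completion and project it onto the span of the $\hat E_i$. This gives $L=D_h+\xi$ with $\xi\in\mathcal H^\perp$. Write $h=\sum_jh_je^{i\omega_j\vartheta}$, where $\omega_j=2\pi j/\beta$, and set $z_j=e^{i\omega_j\alpha}$. By Proposition \ref{prop:circle},
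\[
\lambda^{-n}\deg_L(f^n)=\beta\sum_{j\in\Z}(1-\omega_j^2)|h_j|^2z_j^n-\langle\Phi^n\xi,\xi\rangle .
\]
The series converges absolutely and the $z_j$ are distinct. Since $D_h^2>0$, the measure $h''+h$ is a non-zero sum of Dirac masses. So $h_j\neq0$ for infinitely many $j$.

By the mean ergodic theorem, the Ces\`aro limit of $z^{-n}\langle\Phi^n\xi,\xi\rangle$ exists and is non-negative whenever $|z|=1$. Hence the Ces\`aro limit of $z^{-n}\lambda^{-n}\deg_L(f^n)$ is negative for infinitely many $z$. For a bounded linear recurrent sequence, only finitely many of these limits are non-zero.
\end{proof}

\subsection{Uniformisation by a torus}
\begin{thm}\label{thm:torus}
A separable irrational rotation is exceptional. The surface $X_0$ is then the quotient of $\G$ by a cyclic group of order $N\in\{1,2,3,4,6\}$, and it is singular if $N>1$.
\end{thm}

\begin{proof}
\emph{Step 1: $\lambda_2$ is invertible in $\kk$.} Since $\V$ is not a tree, a resolution of $X_0$ contains no open set of the form $\mathbf A^1\times C$. By the theorem of Miyanishi and Russell, its logarithmic Kodaira dimension is non-negative. A separable endomorphism acts bijectively on logarithmic pluricanonical forms (see \cite[Chapter 10]{Abb} for both facts). So there is such a form $\omega\neq0$, of some weight $k\geq1$, with $f^*\omega\in\kk^\times\omega$.

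At a node, write $\omega=\varphi\,(\frac{dx}x\wedge\frac{dy}y)^{k}$. Setting $\ell(v)=v(\varphi)$ defines a continuous homogeneous function $\ell\geq0$ on the cone over $\Gamma$. In the charts of Lemma \ref{lem:map}(2), the logarithmic Jacobian $\psi$ of $f$ is regular, with value $\pm\lambda_2$ at the node. We have $\ell(v)=\ell(f_*v)+k\,v(\psi)$. The maximum $\mu$ of $\ell$ on $\rho=1$ thus satisfies $\mu\geq\lambda\mu$. So $\ell=0$ and $\psi$ is a unit.

\emph{Step 2: B\"ottcher coordinates.} Fix an open edge $J$ of $\Gamma$, viewed as an interval of angles, and local coordinates $x,y$ at its node. Write $\x^m$ for the monomial with exponent $m\in M=\Z^2$. For a compact arc $I\subset J$, let $\OO_I$ be the ring of series $\sum c_m\x^m$ whose terms have valuation tending to $+\infty$ uniformly on $I$, where valuations are normalised by $\rho=1$. It contains $\kk[X_0]$. Let $G_I$ be the group of series $1+\varepsilon$ with $v(\varepsilon)>0$ on $I$. By Step 1, it is uniquely $\lambda_2$-divisible.

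Call $n$ a \emph{return} of $I$ if $f^n(I)\subset J$. There are infinitely many. For such $n$, and for $v$ above $I$, the values $v(f^{n*}x)$ and $v(f^{n*}y)$ depend only on the retraction of $v$ to $I$. So no curve of zeros or poles of these two functions has an end above $I$, and each of them has a dominant monomial on $I$. Thus $f^{n*}$ extends to a continuous map $\OO_{f^n(I)}\to\OO_I$, which multiplies valuations by $\lambda^n$, and
\[
f^{n*}\x^m\in\kk^\times\,\x^{B_nm}\,\eta_n(B_nm).
\]
Here $B_n$ is an integer matrix of determinant $\lambda_2^n$, and $\eta_n:M\to G_I$ is a homomorphism. The transpose of $B_n$ is $\lambda^ne^{i(n\alpha+j\beta)}$, for the integer $j$ such that $I+n\alpha+j\beta\subset J$.

Let $n<n'$ be returns of $I$, and let $\eta'$ be the homomorphism attached to the return $n'-n$ of $f^n(I)$. Then
\begin{equation}\label{eq:cocycle}
\eta_{n'}(B_nm)=\eta_n(B_nm)\,f^{n*}\eta'(m).
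\end{equation}
Let $I_0$ be a compact arc in the interior of $I$. A lattice vector which is positive on $f^n(I)$ is at least $\delta$ on $f^n(I_0)$, where $\delta>0$ depends only on the distance from $I_0$ to $\partial I$. So $f^{n*}\eta'(m)-1$ has valuation $\geq\delta\lambda^n$ on $I_0$. Hence $\eta_n$ converges in $\OO_{I_0}$ along the returns of $I$.

The limits are compatible when $I$ increases, and define a homomorphism $\eta$ over all of $J$. Set $\chi^m=\x^m\eta(m)$. Letting $n'\to\infty$ in \eqref{eq:cocycle}, we get
\begin{equation}\label{eq:bottcher}
f^{n*}\chi^m\in\kk^\times\chi^{B_nm}.
\end{equation}

\emph{Step 3: regular functions are Laurent polynomials in $\chi$.} The substitution $\x^m\mapsto\chi^m$ is an automorphism of each $\OO_I$, since it differs from the identity by an operator which raises valuations by a fixed positive amount. So every $P\in\kk[X_0]$ has a unique expansion $\sum c_m\chi^m$, valid over $J$.

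Let $\Theta$ be the set of directions $v$ in the plane of weights such that, for every $P$, the values $\langle v,m\rangle$ tend to $+\infty$ on the support of this expansion. It contains $J$. By \eqref{eq:bottcher}, the support of $f^{n*}P$ is the image under $B_n$ of the support of $P$. So $\Theta$ is stable under a rotation of angle $n\alpha+j\beta$, which for $n\geq1$ is non-zero and smaller than the length of $J$. Hence $\Theta$ contains all directions. Using two opposite directions, we see that all supports are finite.

We obtain a dominant morphism $\pi$ from $\G=\operatorname{Spec}\kk[\chi^m:m\in M]$ to $X_0$. The exponents of the elements of $\kk[X_0]$ generate $M$, since $M$ is the value group of an irrational point of $J$.

\emph{Step 4: the quotient.} For each pair $(n,j)$ with $n\geq0$ and $|n\alpha+j\beta|$ smaller than the length of $J$, formula \eqref{eq:bottcher} extends $f^{n*}$ to a monomial automorphism, with constant factors, of the group algebra $\kk[M\otimes\Q]$. These pairs generate $\Z^2$, because $\Z\alpha+\Z\beta$ is dense in $\R$. Write $(1,0)$ and $(0,1)$ as differences of sums of such pairs. Let $\gamma_1,\gamma_2$ be the corresponding compositions of automorphisms. Then $\gamma_2^{-1}\gamma_1$ restricts on $\kk[X_0]$ to $f^*$ in the first case and to the identity in the second. In both cases it maps $M$ into $M$. This gives endomorphisms $g$ and $s$ of $\G$, with matrices $\lambda e^{i\alpha}$ and $e^{i\beta}$, such that
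\[
\pi\circ g=f\circ\pi,\qquad \pi\circ s=\pi .
\]
The rotation $e^{i\beta}$ preserves a lattice, so its order $N$ is $1,2,3,4$ or $6$. Thus $\beta$ is a rational angle and $\alpha$ is not, so that $g$ satisfies \eqref{eq:angle}. The translation $s^N$ fixes $\kk[X_0]$, hence it is trivial.

The map $\pi$ sends the arc $J$ of the circle of $\G$ identically onto $J\subset\Gamma$. It sends every valuation above this arc to infinity: consider a regular function which is a unit times $x^{-a}y^{-b}$ at the node, with $a,b>0$. Every valuation at infinity of $\G$ has a $g$-iterate above $J$. So $\pi$ is proper, hence finite.

By equivariance, $\pi$ is a local isometry from the circle of $\G$ to $\Gamma$. So $\beta$ is $1/N$ of a full turn, and this covering of circles has degree $N$. As in Lemma \ref{lem:core}, the circle of $\G$ is the whole preimage of $\Gamma$. A divisorial point of $J$ therefore has $N$ preimages, permuted transitively by $s$. The one in $J$ has ramification index and residue degree $1$, because $\chi^m$ has leading term $\x^m$. So $\deg\pi=N$, and $X_0=\G/\langle s\rangle$.

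If $N>1$, each non-trivial power of $s$ has a finite non-empty set of fixed points. The quotient is then singular, by purity of the branch locus.
\end{proof}

\subsection{Proofs of the theorems}
In Theorem \ref{thm:C}, the implication $(1)\Rightarrow(2)$ is Lemma \ref{lem:recurrence}, whose proof applies to any $f$. The implication $(2)\Rightarrow(3)$ is Proposition \ref{prop:norec}, and $(3)\Rightarrow(1)$ is Proposition \ref{prop:wild}.

A separable irrational rotation is exceptional by Theorem \ref{thm:torus}. Conversely, let $f$ be exceptional, induced by $g$ through the quotient map $\pi$. The map $g$ is an irrational rotation, and $\deg_{\pi^*L}(g^n)=\deg\pi\cdot\deg_L(f^n)$. So $f$ does not satisfy (2), and it is an irrational rotation. This proves Theorem \ref{thm:C}.

Theorems \ref{thm:A} and \ref{thm:B} now follow from Theorem \ref{thm:C} and Proposition \ref{prop:tame}. \qed

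\section{Examples}\label{sec:examples}
\subsection{A cubic growth rate on the plane}
Let $\zeta=e^{2i\pi/3}$ and consider the endomorphism of $\C^2$
\[
f(x,y)=\Bigl(x+x^2(y^2+y+1),\ \tfrac{\zeta}{3}(4y-y^4)\Bigr),
\]
for which $\lambda_1=4$. The cube roots of unity form a cycle of simple critical points of the second coordinate. Let $\ord_E$ be the monomial valuation with weights $(1,2)$ in $(1/x,y-1)$, and write $f^n=(x_n,y_n)$. Then $\ord_E(y_n-\zeta^n)=2^{n+1}$. So the order of the pole of $x_n$ doubles when $3$ divides $n$, and is unchanged otherwise. For the line at infinity $D$ of $\mathbf P^2$ we get
\[
\ord_E(f^{n*}D)=2^{\lceil n/3\rceil}.
\]
The growth rate $2^{1/3}$ has degree $3$. Thus one cannot take $m=1$ or $m=2$ in Theorem \ref{thm:B}.

\subsection{The Cayley cubic}
The surface $x^2+y^2+z^2=xyz+4$ is the quotient of $\G$ by $(u,v)\mapsto(u^{-1},v^{-1})$. The monomial map $(uv^{-2},u^2v)$, whose matrix has eigenvalues $1\pm2i$, induces an exceptional endomorphism of it. The other complex surfaces $x^2+y^2+z^2=xyz+c$ with $c\neq0,4$ are smooth and are not tori. They also have a circle at infinity, but by Theorem \ref{thm:torus} all their dominant endomorphisms satisfy (1) and (2) of Theorem \ref{thm:A}.

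\end{document}
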